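# Moore's exponent problem and the laws of a loop space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moore conjectured that a rationally elliptic finite complex has a homotopy exponent at every prime. This has recently been disproved. We prove that the conclusion holds at $p$ whenever the $p$-local loop space is homotopy nilpotent, and more generally whenever it satisfies a group law that fails in $\mathbb Z/p\wr\mathbb Z$. For an arbitrary elliptic complex, the same method bounds the order of every $p$-torsion element of $\pi_n$ by a linear function of $n$.

## Introduction

A simply connected finite complex $X$ is *elliptic* if $\pi_*(X)\otimes\mathbb Q$ is finite dimensional. It *has an exponent at $p$* if one power of $p$ kills the $p$-torsion of all the groups $\pi_n(X)$. In the late 1970s Moore conjectured that every elliptic complex has an exponent at every prime.

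This holds for spheres, by James [Ja] and Toda [To], and for finite H-spaces, by Long [Lo] (see also Stanley [St]). McGibbon and Wilkerson [MW] proved it for each elliptic complex at all but finitely many primes. In general it is false. Huang, Li, Wu and Yang [HLWY] construct, for every $p$, a rationally contractible finite complex with no exponent at $p$, and the preprint [Ce] gives one at the prime $3$. Two problems remain: to find an integral hypothesis that can replace ellipticity, and to bound the growth of the torsion when there is no exponent.

Rationally, ellipticity is a nilpotence condition: $X$ is elliptic exactly when the Lie algebra $\pi_*(\Omega X)\otimes\mathbb Q$ is nilpotent [FHJLT]. We show that nilpotence at $p$ gives an exponent at $p$, and that much less suffices. A word $w(x_1,\dots,x_r)$ is a *law* of a loop space $G$ if the word map $G^r\to G$ is null-homotopic. For example, $G$ is *homotopy nilpotent* in the sense of Berstein and Ganea [BG] if an iterated commutator $[x_1,[x_2,\dots,x_r]\dots]$ is a law.

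**Theorem 0.1.** *Let $X$ be an elliptic simply connected finite complex, and let $p$ be a prime.*

1. *If $\Omega X_{(p)}$ has a law that does not hold in the group $\mathbb Z/p\wr\mathbb Z$, then $X$ has an exponent at $p$. This applies if $\Omega X_{(p)}$ is homotopy nilpotent, or satisfies an Engel law $[x,[x,\dots,[x,y]\dots]]$.*
2. *Without further hypothesis, there is a constant $C$ such that, for every $n$, each $p$-torsion element of $\pi_n(X)$ has order at most $Cn$.*

Part (1) implies that every simply connected finite complex of finite cocategory has an exponent at every prime (Corollary 5.2). For simply connected complexes, Long's theorem is the case of cocategory one. The closest earlier result to part (2) is due to Barratt [Ba]. For suspensions whose identity has finite order he obtained a polynomial bound, which is linear for double suspensions. Part (2) extends the linear bound to all elliptic complexes.

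Both parts come from one obstruction argument. We map a tower of odd spheres $E$ to $X$ by a rational equivalence, and try to lift a power map of $\Omega X$ to $\Omega E$. The obstructions lie in finitely many groups of finite exponent. Raising a map to the $N$-th power multiplies its obstruction by
$$1+c+\dots+c^{N-1}=\sum_{k\ge1}\binom Nk(c-1)^{k-1},$$
where $c$ is a conjugation operator. A law forces a polynomial equation on $c$. Without a law, $c$ is still unipotent on each Postnikov section. The main construction, in Section 3, provides enough group structure on the fibre of $E\to X$ for these powers to make sense. It imitates the normal congruence subgroups of a nilpotent group.

Resolving elliptic spaces by spheres is already the method of [MW] at large primes. The idea of simplifying a rational model by adding spherical fibrations, used in Appendix B, appears in the work of Greenlees, Hess and Shamir [GHS]. We do not claim that the hypothesis in (1) is necessary, and we do not decide whether polynomial growth of $H_*(\Omega X;\mathbb F_p)$ would suffice.

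## 1. Reminders on fibrations and obstructions

Fix a prime $p$. Fibres, fibre products and orbit spaces are homotopy fibres, homotopy fibre products and homotopy orbits. Commutative diagrams include their homotopies. A *group* is a grouplike associative monoid in spaces.

We call a space *finite* if it is simply connected and $p$-local, and its total reduced homology is a finitely generated $\mathbb Z_{(p)}$-module. A fibration with finite base and fibre has finite total space. The symbols $S^m$, $U(k)$ and $BU(k)$ denote $p$-localizations.

We use the following standard facts.

1. The torsion in $\pi_*(S^{2k+1})$ has an exponent [Ja, To]. Hence, if $Z'\to Z$ is a finite composite of fibrations whose fibres are odd spheres, one power of $p$ kills the kernel and cokernel of $\pi_n(Z')\to\pi_n(Z)$ for all large $n$.

2. Let $X$ be pointed and connected, and put $G=\Omega X$. Taking fibres identifies spaces over $X$ with $G$-spaces, and spaces over $X$ with a section with pointed $G$-spaces. Spaces over $X\times X$ correspond to *bispaces*, that is, spaces with commuting left and right $G$-actions. The diagonal corresponds to the bispace $G$, and fibre product over $X$ corresponds to $\times_G$. Restriction to the diagonal gives the conjugation action $z\mapsto gzg^{-1}$.

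3. If $Y$ is a finite connected complex and $K$ is a connected group, then $[Y,K]$ is nilpotent [Wh, Chapter X]. Apply this to the two projections $K\times K\to K$ of a unitary group, and localize. It follows that $U(k)$ satisfies an Engel law.

For a space $Y$, a pointed space $Z$ and $i\ge1$, put
$$\pi_i^Y(Z)=\pi_i(\operatorname{Map}(Y,Z),*).$$
If a group $K$ acts on $Z$ preserving the base point, a map $b:Y\to K$ acts pointwise on $\operatorname{Map}(Y,Z)$. We write $c_b$ for the induced automorphism of $\pi_i^Y(Z)$. It commutes with the long exact sequence of a fibre sequence of pointed $K$-spaces. A group always acts on itself by conjugation. The groups $\pi_i^Y(K)$ are abelian.

Now let $(X,A)$ be a CW pair of simply connected spaces, with base point in $A$ and no relative cells of dimension at most one. Let $X_i$ be the union of $A$ and the $i$-skeleton. Let $\widetilde X\to X$ be the path fibration, with fibre $G$. Write $\widetilde X_i$ and $\widetilde A$ for its restrictions to $X_i$ and $A$.

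**Proposition 1.1.** *Let $H$ be a connected group, let $i\ge1$, and let $u:\widetilde X_i\to H$ be a map. Put $\beta=u|_G$. There is a cellular cocycle $o(u)\in C^{i+1}(X,A;\pi_i^G(H))$ with the following properties.*

1. *If $o(u)$ is a coboundary, the restriction of $u$ to $\widetilde X_{i-1}$ extends to $\widetilde X_{i+1}$.*
2. *For the pointwise power, $o(u^N)=(1+c_\beta+\dots+c_\beta^{N-1})\,o(u)$.*
3. *If $u$ factors as $\widetilde X_i\xrightarrow{v}Z\xrightarrow{f}H$, then $o(u)$ takes values in the image of*
$$\pi_i(\operatorname{Map}(G,Z),v|_G)\xrightarrow{f_*}\pi_i(\operatorname{Map}(G,H),\beta)\cong\pi_i^G(H).$$
*The last isomorphism is right translation by $\beta^{-1}$.*

*Proof.* A map $\widetilde X_i\to H$ is a section over $X_i$ of the fibration whose fibre at $x$ is $\operatorname{Map}(\widetilde X_x,H)$. These fibres are groups, so their components are simple spaces. The spaces $X_i$ are simply connected, so the local coefficient systems are constant.

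Take $o(u)$ to be the usual obstruction cocycle for extending this section [Wh, Chapter VI]. Then (1) is its basic property, and (3) is naturality for maps of fibrations. For (2), apply naturality to the fibrewise $N$-th power map and use
$$(a\beta)^N\beta^{-N}=a\,(\beta a\beta^{-1})\cdots(\beta^{N-1}a\beta^{1-N}).\qquad\square$$

## 2. The conjugation operator

**Definition 2.1.** Let $X$ be a simply connected $p$-local space and put $G=\Omega X$. We call $X$ *quasi-unipotent* if there is a polynomial $P\in\mathbb Z[T^{\pm1}]$, nonzero modulo $p$, such that
$$P(c_b)=0\quad\text{on }\pi_i^Y(G)$$
for every space $Y$, every map $b:Y\to G$ and every $i\ge1$.

This is the only consequence of a law that we need.

**Proposition 2.2.** *If $G$ has a law that fails in $\mathbb Z/p\wr\mathbb Z$, then $X$ is quasi-unipotent.*

*Proof.* Let $w(x_1,\dots,x_r)$ be the law. Suppose that some variable has exponent sum $m\ne0$. Setting the other variables equal to $1$ shows that $x^m$ is a law, and we take $P=T^m-1$.

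Suppose now that all exponent sums vanish. Write $\mathbb Z/p\wr\mathbb Z=\mathbb F_p[T^{\pm1}]\rtimes\langle T\rangle$. Choose a tuple on which $w$ is nontrivial, with images $T^{n_1},\dots,T^{n_r}$ in $\langle T\rangle$. Expanding the word gives $P_1,\dots,P_r\in\mathbb Z[T^{\pm1}]$ such that
$$w(a_1T^{n_1},\dots,a_rT^{n_r})=\sum_jP_j(T)a_j$$
in $\Lambda\rtimes\langle T\rangle$, for every $\mathbb Z[T^{\pm1}]$-module $\Lambda$ and all $a_j\in\Lambda$. By the choice of the tuple, some $P_j$ is nonzero modulo $p$.

Take $\Lambda=\pi_i^Y(G)$, with $T$ acting as $c_b$. Sending $T$ to $b$ defines a homomorphism $\Lambda\rtimes\langle T\rangle\to[S^i\times Y,G]$. It is injective on $\Lambda$, and its target satisfies $w$. Setting $a_k=0$ for $k\ne j$ gives $P_j(c_b)=0$. $\square$

For an Engel law, the same computation gives $(c_b-1)^m=0$ for some $m$. In particular, Engel laws fail in $\mathbb Z/p\wr\mathbb Z$, and therefore so do nilpotence laws.

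**Proposition 2.3.** *Let $X'=X\times_{BU(k)}BU(k-1)$ be the sphere bundle associated with a map $X\to BU(k)$. If $X$ is quasi-unipotent and $X'$ is simply connected, then $X'$ is quasi-unipotent.*

*Proof.* The group $G'=\Omega X'$ is the fibre product of $G$ and $U(k-1)$ over $U(k)$. For $b:Y\to G'$ we obtain an exact sequence compatible with $c_b$:
$$\pi_{i+1}^Y(U(k))\to\pi_i^Y(G')\to\pi_i^Y(G)\oplus\pi_i^Y(U(k-1)).$$
By fact (3), a fixed power $(c_b-1)^m$ kills the two terms coming from unitary groups. If $P$ works for $X$, then $(T-1)^{2m}P$ works for $X'$. $\square$

## 3. Spherical towers

For odd $m\ge3$, let $\mathcal B_m$ be the classifying space of the identity component $\operatorname{aut}_1(S^m)$ of the self-equivalences of $S^m$. It classifies oriented fibrations with fibre $S^m$.

Since $S^m_{\mathbb Q}=K(\mathbb Q,m)$, fibrewise rationalization gives a rational equivalence
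$$\mathcal B_m\to K(\mathbb Q,m+1).$$
It is covered by a map from the universal spherical fibration to the path fibration.

**Definition 3.1.** A *spherical tower* of height $h$ over a finite space $B$ is a sequence
$$W=W_h\to W_{h-1}\to\dots\to W_0=B$$
with compatible sections $e:B\to W_j$, constructed as follows. The fibration $W_j\to W_{j-1}$ is classified by a map of pairs $(W_{j-1},B)\to(\mathcal B_{m_j},*)$, with $m_j\ge3$ odd. It is thus trivialized over $B$, and the next section is given by the base point of $S^{m_j}$.

A *refinement* $W'\to W$ is a map of towers, over and under $B$, between towers with the same dimensions $m_j$. Its degree on each sphere is required to be a positive power of $p$.

Refinements are closed under composition, and are rational equivalences on fibres.

**Proposition 3.2.** *Let $W$ be a spherical tower over $B$.*

1. *$W$ has a refinement.*
2. *Let $B'\to B$ be a map of finite spaces, and let $Z\to Z_0$ be a rational equivalence of simply connected $p$-local spaces. Suppose given a commutative square*
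$$\begin{array}{ccc}B'&\longrightarrow&Z\\ \downarrow&&\downarrow\\ W\times_BB'&\longrightarrow&Z_0.\end{array}$$
*After replacing $W$ by a refinement, the square has a diagonal filler.*

*Proof.* We argue by induction on $h$. Both statements are trivial for $h=0$. We first record the effect of refinements on cohomology.

**Lemma 3.3.** *A composite of $h$ refinements of towers of height $h$ induces zero on $H^*(W\times_BB',B';\mathbb F_p)$.*

*Proof.* After base change we may suppose that $B'=B$. Let $x\in H^*(W_j;\mathbb F_p)$, and pull it back along a refinement. The degree on $S^{m_j}$ is divisible by $p$, so the fibre integral of the pullback is zero. By the Gysin sequence, the pullback comes from $W'_{j-1}$.

After $h$ refinements, every class of $W$ therefore comes from $B$. If it vanishes on the section, it has become zero. Since the section is a retract, the relative cohomology consists exactly of such classes. $\square$

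Suppose that (1) holds in height $h$. There is then an infinite sequence of refinements of $W$, each a composite of $h$ refinements. The corresponding pairs $(W\times_BB',B')$ have finitely generated homology, which vanishes above a common degree. Lemma 3.3 and Proposition A.1 give (2) in height $h$.

It remains to deduce (1) in height $h$ from (2) in height $h-1$. Put $m=m_h$, and fix a pointed map $\varphi:S^m\to S^m$ of degree $p$. Let $\mathcal D$ classify fibrewise maps $\xi'\to\xi$ of degree $p$ between oriented $S^m$-fibrations. It fibres over $\mathcal B_m\times\mathcal B_m$, with fibre the component $\operatorname{Map}_p(S^m,S^m)$.

The projection $\mathcal D\to\mathcal B_m$ recording $\xi$ has as its fibre the orbit space of $\operatorname{aut}_1(S^m)$ acting on this component by precomposition. The orbit map $g\mapsto\varphi g$ is a rational equivalence. Hence the universal cover $\widetilde{\mathcal D}$, pointed at $\varphi$, maps to $\mathcal B_m$ by a rational equivalence of simply connected $p$-local spaces.

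By (2), after refining $W_{h-1}$, the classifying map of $W_h$ lifts to a map of pairs $(W'_{h-1},B)\to(\widetilde{\mathcal D},*)$. The resulting fibration $\xi'$ is trivialized over $B$, where its map to $\xi$ is $\varphi$. Its total space is the required refinement. $\square$

For the rest of this section and the next, $X$ is a finite space such that
$$\pi_*(X)\otimes\mathbb Q\ \text{ is finite dimensional and concentrated in odd degrees.}\tag{$*$}$$
An *approximation* of $X$ is a spherical tower $s:W\to X$ together with a map $t:W\to X$ such that:

- $te=\mathrm{id}_X$;
- the restriction $t:E\to X$ to the fibre $E$ of $s$ is a rational equivalence.

A refinement of an approximation is again an approximation.

**Corollary 3.4.** *The space $X$ has an approximation.*

*Proof.* Write $X_{\mathbb Q}=P_h\to\dots\to P_0=*$ as a tower of principal fibrations with fibres $K(\mathbb Q,m_j)$. By $(*)$, the $m_j$ are odd and at least $3$. We construct maps $W_j\to P_j$ under $X$ whose restrictions to the fibre of $W_j\to X$ are rational equivalences.

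Suppose that this is done for $j-1$. The $k$-invariant, together with the lift $X\to P_j$, defines a map of pairs
$$(W_{j-1},X)\to(K(\mathbb Q,m_j+1),*).$$
After refinement it lifts to $(\mathcal B_{m_j},*)$, by Proposition 3.2. This lift defines $W_j$, and fibrewise rationalization gives the map $W_j\to P_j$ under $X$.

Finally, refine once more to lift $W_h\to X_{\mathbb Q}$ along $X\to X_{\mathbb Q}$, relative to the section. $\square$

Put $G=\Omega X$. To an approximation we attach the following objects.

- The bispace $F$ corresponding to $(t,s):W\to X\times X$. As a left $G$-space it is the fibre of $t:E\to X$. In particular it is connected.
- The map of bispaces $\pi:G\to F$ corresponding to $e$. It is the connecting map in the fibre sequence $\Omega E\to G\to F\to E\to X$.
- The connected group $H=\operatorname{aut}_1(F)$, and the homomorphism $\rho:G\to H$ given by the left action.
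- The evaluation map $\mathrm{ev}:H\to F$ at $\pi(1)$. It satisfies $\mathrm{ev}\circ\rho=\pi$.

For a refinement $W'$ we use the same notation with primes.

**Corollary 3.5.** *Every approximation $W$ has a refinement $W'$ for which there is a map of bispaces $f:F'\to H$ with $f\pi'=\rho$ as maps of bispaces. Here $G$ acts on both sides of $H$ through $\rho$.*

*Proof.* Form $W\times_XE$ using $s:W\to X$ and $t:E\to X$. Map it to $X$ by applying $t$ to the first factor. On the section $E$ this map is $t:E\to X$, so there it has the identity of $E$ as a lift to $E$.

Apply Proposition 3.2 with $B'=E$ and with $Z\to Z_0$ equal to $t:E\to X$. We obtain a map
$$W'\times_XE\to E$$
over $X$ and under $E$. By fact (2), this is a left equivariant map $F'\times_GF\to F$ whose restriction to $G\times_GF=F$ is the identity.

Its adjoint is a map of bispaces $f:F'\to\operatorname{Map}(F,F)$ with $f\pi'=\rho$. Since $F'$ is connected, it lands in $H$. $\square$

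With the conjugation actions, $f$ is a map of pointed $G$-spaces.

**Proposition 3.6.** *Suppose that $X$ is quasi-unipotent, with polynomial $P$, and that $W$ has height $h$. For every $b:Y\to G$ and $i\ge1$, the operator $P(c_b)(c_b-1)^h$ kills the image of $f_*:\pi_i^Y(F')\to\pi_i^Y(H)$.*

*Proof.* Regard $W'\to X\times X$ as a map of spaces with a section over the second factor. Its fibrewise fibre sequence gives a fibre sequence of pointed $G$-spaces
$$G\xrightarrow{\pi'}F'\to E',$$
with the conjugation actions on the first two terms.

The pointed $G$-space $E'$ is a tower $E'_h\to\dots\to E'_0=*$ with fibres $S^{m_j}$. The action on each of these spheres is trivial, because the corresponding fibration is trivialized along the section.

For $a\in\pi_i^Y(F')$ put $\delta(a)=c_b(a)a^{-1}$. Suppose that $a$ has trivial image in $\pi_i^Y(E'_{j-1})$. Its image in $\pi_i^Y(E'_j)$ then comes from the sphere, so it is fixed by $c_b$. Thus $\delta(a)$ has trivial image in $\pi_i^Y(E'_j)$.

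It follows that, for any $a$, we have $\delta^h(a)=\pi'_*(a_0)$ for some $a_0\in\pi_i^Y(G)$. In the abelian group $\pi_i^Y(H)$ this gives
$$(c_b-1)^hf_*(a)=\rho_*(a_0),$$
and $P(c_b)$ kills the right side. $\square$

## 4. Power maps of the loop space

We come to the central statement.

**Theorem 4.1.** *Let $X$ be a finite space satisfying $(*)$, and let $t:E\to X$ come from an approximation.*

1. *If $X$ is quasi-unipotent, then for some $N\ge1$ the $N$-th power map of $\Omega X$ lifts to $\Omega E$.*
2. *In all cases there is a constant $C$ such that, for every $n\ge1$, the cokernel of $\pi_{n+1}(E)\to\pi_{n+1}(X)$ is killed by a power of $p$ not exceeding $Cn$.*

*Proof.* For every refinement $W'$, the relative homology $H_*(X,E';\mathbb Z)$ is a finite $p$-group. The dimensions of the spheres do not change under refinement. We can therefore choose $D\ge2$ such that $H^i(X,E';\Lambda)=0$ for all $i>D$, all abelian groups $\Lambda$ and all refinements.

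*Proof of (1).* Start with $W^0=W$ and apply Corollary 3.5 repeatedly. This gives approximations $W^1,\dots,W^D$ and maps
$$f^j:F^j\to H^{j-1},\qquad f^j\pi^j=\rho^{j-1}.$$
(The superscripts on $W,E,F,H,f,\pi,\rho$ are indices.)

Replace $E^D\to X$ by a CW pair $(X,A)$ as in Proposition 1.1. Choose a power $q$ of $p$ that kills $H_*(X,A;\mathbb Z)$. By the split universal coefficient sequence, $q$ kills the cohomology of the pair with any coefficients.

**Lemma 4.2.** *For $1\le i\le D$ there is a map $v_i:\widetilde X_i\to F^{D+1-i}$ whose restriction to $G$ is $\pi^{D+1-i}\circ b_i$, where $b_i:G\to G$ is a positive power map.*

*Proof.* The space $\widetilde X_1=\widetilde A$ is the fibre $F^D$, and the inclusion of $G$ is $\pi^D$. We take $v_1$ and $b_1$ to be identities.

Suppose that $v_i$ is given, with $i<D$. Put $j=D+1-i$ and $u=f^jv_i$. The restriction of $u$ to $G$ is $\beta=\rho^{j-1}b_i$. Let
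$$\Lambda=\operatorname{im}\bigl(f^j_*:\pi_i^G(F^j)\to\pi_i^G(H^{j-1})\bigr).$$
Right translation by $b_i^{-1}$ identifies $\pi_i(\operatorname{Map}(G,F^j),\pi^jb_i)$ with $\pi_i^G(F^j)$. Since $f^j$ is right equivariant, Proposition 1.1(3) shows that the cocycle $o(u)$ takes values in $\Lambda$.

The subgroup $\Lambda$ is stable under $c_\beta^{\pm1}$. By Proposition 3.6 it is killed by $Q(c_\beta)$, where $Q=(T-1)^hP$. Thus the cohomology of $(X,A)$ with coefficients in $\Lambda$ is a module over
$$R=\mathbb Z[T^{\pm1}]/(q,Q),$$
with $T$ acting as $c_\beta$.

The ring $R/p$ is finite, since $Q$ is nonzero modulo $p$. As $p$ is nilpotent in $R$, the ring $R$ is finite too. Let $r$ be the order of the unit $T$, and put $M=qr$. Then
$$1+T+\dots+T^{M-1}=q(1+T+\dots+T^{r-1})=0\quad\text{in }R.$$

By Proposition 1.1(2), $o(u^M)$ is a coboundary. Hence there is a map $u':\widetilde X_{i+1}\to H^{j-1}$ that agrees with $u^M$ on $\widetilde A$. Its restriction to $G$ is $\rho^{j-1}\circ b_i^M$, where $b_i^M$ is the pointwise power. We take $v_{i+1}=\mathrm{ev}\circ u'$ and $b_{i+1}=b_i^M$. $\square$

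Now consider $f^1v_D:\widetilde X_D\to H^0$. All remaining obstruction groups vanish, so its restriction to $\widetilde A$ extends over the contractible space $\widetilde X$. Therefore $\rho\circ b_D$ is null-homotopic, and so is
$$\pi\circ b_D=\mathrm{ev}\circ\rho\circ b_D:G\to F.$$
The fibre of $\pi$ is $\Omega E$, which proves (1).

*Proof of (2).* Apply Corollary 3.5 once, and replace $E'\to X$ by a pair $(X,A)$. Choose $q$ for this pair as above. Let $K=\tau_{\le n}H$ be the Postnikov section of the group $H$, and let
$$u:\widetilde A=F'\xrightarrow{f}H\to K,\qquad\beta=u|_G.$$

The Postnikov tower of $K$ is a tower of pointed $K$-spaces with $n$ Eilenberg–MacLane fibres. The connected group $K$ acts trivially on each of them, since the identity component of the pointed self-equivalences of an Eilenberg–MacLane space is contractible. The long exact sequences give
$$(c_\beta-1)^n=0\quad\text{on }\pi_i^G(K),\qquad i\ge1.$$

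Let $p^a$ be the least power of $p$ with $p^a\ge n$, and put $N_0=qp^a$. The identity $k\binom{N_0}{k}=N_0\binom{N_0-1}{k-1}$ shows that $q$ divides $\binom{N_0}k$ for $1\le k<n$. On every obstruction group we therefore have
$$c_\beta^{N_0}=\sum_{0\le k<n}\binom{N_0}k(c_\beta-1)^k=1.$$

Start the extension process with $u^{N_0}$. At every stage the restriction to $G$ is a power of $\beta^{N_0}$, so its conjugation operator is the identity on the obstruction group. By Proposition 1.1, taking a $q$-th power multiplies the obstruction class by $q$, and so kills it.

Only the stages $i=1,\dots,D-1$ can be obstructed. Thus $u^N$ extends over $\widetilde X$ for
$$N=p^aq^D\le pq^Dn.$$
In particular $\beta^N$ is null-homotopic. Since $\pi_n(H)=\pi_n(K)$, the integer $N$ kills the image of $\rho_*:\pi_n(G)\to\pi_n(H)$. It therefore kills the image of $\pi_n(G)\to\pi_n(F)$, which is the cokernel in the statement. $\square$

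## 5. Exponents of elliptic complexes

*Proof of Theorem 0.1.* Localize $X$ at $p$. By Proposition B.1 there is a finite composite $X'\to X$ of unitary sphere bundles, with finite total spaces, such that $X'$ satisfies $(*)$. Under the hypothesis of part (1), $X'$ is quasi-unipotent by Propositions 2.2 and 2.3.

Choose an approximation of $X'$, with associated map $E\to X'$. By fact (1), a fixed power of $p$ kills both $\pi_n(E)$ and the cokernel of $\pi_n(X')\to\pi_n(X)$ for all large $n$. Theorem 4.1 bounds the exponent of the cokernel of $\pi_n(E)\to\pi_n(X')$. The bound is constant under the hypothesis of part (1), and linear in $n$ in general.

This proves both parts for large $n$. The finitely many remaining homotopy groups are finitely generated. $\square$

For nilpotent loop spaces, ellipticity need not be assumed.

**Corollary 5.1.** *Let $X$ be a simply connected finite complex. If $\Omega X_{(p)}$ is homotopy nilpotent, for instance homotopy commutative, then $X$ has an exponent at $p$.*

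*Proof.* Sufficiently long Samelson products vanish, so the Lie algebra $\pi_*(\Omega X)\otimes\mathbb Q$ is nilpotent. For a simply connected finite complex, the sum of the solvable ideals of this Lie algebra is finite dimensional [FHJLT]. Hence $X$ is elliptic, and Theorem 0.1 applies. $\square$

Ganea's cocategory is defined inductively. Contractible spaces have cocategory zero. A space has cocategory at most $k+1$ if it is a homotopy retract of the fibre of a map whose source has cocategory at most $k$. Ganea proved that finite cocategory implies homotopy nilpotence of the loop space [Ga].

**Corollary 5.2.** *A simply connected finite complex of finite cocategory has an exponent at every prime.* $\square$

For rationally contractible complexes, such as the counterexamples of [HLWY] and [Ce], the linear bound is explicit.

**Corollary 5.3.** *Let $X$ be a simply connected finite complex of dimension $D\ge2$. If $p^r$ kills $\widetilde H_*(X;\mathbb Z_{(p)})$, then for all $n\ge1$*
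$$p^{\,rD+\lceil\log_pn\rceil}\;\pi_{n+1}(X)_{(p)}=0.$$

*Proof.* The tower of height zero is an approximation, with $E=E'=*$, $F=F'=G$ and $f=\rho$. The proof of Theorem 4.1(2) applies with $q=p^r$. $\square$

## Appendix A. Lifting along rational equivalences

**Proposition A.1.** *Let $Z\to Z_0$ be a rational equivalence of simply connected $p$-local spaces. Let $\dots\to Y_1\to Y_0$ be a sequence of spaces under $A$. Assume that $H_*(Y_n,A;\mathbb Z_{(p)})$ is finitely generated in each degree, and that each transition map induces zero on $H^*(-,A;\mathbb F_p)$. Suppose given a map $Y_0\to Z_0$ with a lift to $Z$ on $A$.*

*Then for every $D$ there is an $n$ with the following property. The relative lifting problem has a solution after pullback along any map $(Y,A')\to(Y_n,A)$ such that $H_i(Y,A';\mathbb Z_{(p)})=0$ for $i\ge D$.*

*Proof.* Let $\Lambda$ be an abelian $p$-torsion group. We claim that every class in $H^k(Y_n,A;\Lambda)$ dies at a later stage. By finite generation, the class comes from a finite subgroup of $\Lambda$, so we may assume that $\Lambda$ is finite and nonzero. Choose a surjection $\Lambda\to\mathbb Z/p$. At the next stage the class comes from its kernel. The claim follows by induction on $|\Lambda|$.

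Since the spaces are simply connected, the Moore–Postnikov tower of $Z\to Z_0$ consists of principal fibrations [Ha, Theorem 4.71]. Their fibres are $K(\Lambda_k,k)$, $k\ge1$, with $\Lambda_k$ an abelian $p$-torsion group. By the claim, increasing $n$ finitely many times gives a relative lift through the first $D$ stages. On $(Y,A')$ all further obstruction groups vanish. $\square$

**Corollary A.2.** *Let $X$ be a finite space and let $x\in H^{2k}(X;\mathbb Q)$, with $k\ge1$. Some nonzero multiple of $x$ is the rational Euler class of a map $X\to BU(k)$.*

*Proof.* After multiplication, $x$ comes from a map $X\to K=K(\mathbb Z_{(p)},2k)$. Multiplication by $p$ on $K$ induces zero on reduced mod $p$ cohomology, since this cohomology is generated by Steenrod operations on the fundamental class.

Apply Proposition A.1 to the sequence of these self-maps, with $A=*$. For $Z\to Z_0$ take the rational equivalence
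$$(c_1,\dots,c_k):BU(k)\to\prod_{i\le k}K(\mathbb Z_{(p)},2i),$$
and map $K$ to $Z_0$ as the last factor. $\square$

## Appendix B. Removing the even rational homotopy groups

We use Sullivan and Quillen models as in [FHT]. Recall that an oriented $S^{2k-1}$-fibration is modelled by adjoining a generator of degree $2k-1$ whose differential represents the Euler class. By Corollary A.2, every such extension of a model of a finite space, with $k\ge2$, is realized by a unitary sphere bundle after rescaling the generator.

**Proposition B.1.** *Let $X$ be a finite space with $\pi_*(X)\otimes\mathbb Q$ finite dimensional. There is a finite composite $X'\to X$ of unitary sphere bundles, with finite total spaces, such that $X'$ satisfies $(*)$.*

*Proof.* If $\pi_2(X)$ has positive rank, take the circle bundle classified by a surjection $\pi_2(X)\to\mathbb Z_{(p)}$. Its total space is finite, and its $\pi_2$ has smaller rank. We may thus suppose that the minimal model $(\bigwedge V,d)$ of $X$ has all its generators in degrees at least $3$.

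We argue by induction on $\dim V^{\mathrm{even}}$. Let $x$ be an even generator of least degree, and put $U=V^{<|x|}$. Then $U$ is concentrated in odd degrees, and $dx$ is a decomposable cocycle of $\bigwedge U$.

Starting from $\bigwedge U$, adjoin generators of degree $2k-1$ to kill $H^{2k}$, successively for $k=2,3,\dots$. This gives a Sullivan algebra $\mathcal A=\bigwedge(U\oplus U')$ of finite type, with no cohomology in positive even degrees. All its generators are odd, so $\mathcal A$ is minimal.

The corresponding rational space has reduced homology only in odd degrees. Its minimal Quillen model is therefore concentrated in even degrees, and has zero differential. Hence the space is a wedge of spheres, and its Hurewicz map is onto. Dually, the map $H^{>0}(\mathcal A)\to U\oplus U'$ is injective, so every decomposable cocycle of $\mathcal A$ is exact.

Write $dx=d\omega$, with $\omega\in\mathcal A$. The element $\omega$ has even degree, so it is decomposable. It involves only $U$ and the finite dimensional space $U''=(U')^{<|x|}$. Consider
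$$\textstyle\bigwedge V\otimes\bigwedge U''\otimes\bigwedge(y),\qquad dy=x-\omega.$$
This algebra is obtained by adjoining finitely many odd generators of degree at least $3$. It is thus a model of an iterated unitary sphere bundle over $X$.

The linear part of its differential sends $y$ to $x$ and vanishes on the other generators. So the rational homotopy of the total space is finite dimensional, and its even part has dimension $\dim V^{\mathrm{even}}-1$. $\square$
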